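# Infinitely many topological types of tangent cones on a set of codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $N\ge5$ we construct a non-collapsed Ricci limit space with a set of Hausdorff dimension $N-2$ at each point of which there are infinitely many pairwise non-homeomorphic tangent cones. The cross sections include all connected sums formed from any given finite family of manifolds with core metrics. This strengthens a theorem of Reiser and disproves the Colding–Naber conjecture that such points have codimension at least five. For $N\ge 4$ the construction also gives limit spaces whose non-manifold set has dimension $N-2$.

## 1. Introduction

Let $Y$ be a non-collapsed Gromov–Hausdorff limit of $N$-manifolds with Ricci curvature bounded below. By Cheeger–Colding [CC], its tangent cones are metric cones and its singular set has Hausdorff dimension at most $N-2$. Let $\mathcal{NH}(Y)$ be the set of points with two non-homeomorphic tangent cones. The best previous results known to us are the following.

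- Colding–Naber [CN] found a point of $\mathcal{NH}$ in dimension 5. They conjectured that always $\dim_H\mathcal{NH}\le N-5$ ([CN, Conjecture 1.2], [Na, Conjecture 2.9]). Bruè–Pigati–Semola [BPS] proved that $\mathcal{NH}=\emptyset$ for $N=4$.
- Reiser [R1, Theorem A] showed, for $N\ge5$, that any *finite* family of $\ell$ manifolds with core metrics occurs among the cross sections at *one* point. Each of these cross sections has $2\ell-1$ singular points.
- Hu–Huang–Liu [HHL] constructed a three-dimensional limit with non-*isometric* tangent cones on a Cantor set of dimension 1. Products give sets of dimension $N-2$. The cones they exhibit are homeomorphic to Euclidean space.
- It has been conjectured that $Y$ is a topological manifold outside a closed set of codimension 4; see [CC, Conjecture 0.7] and [BPS, §1]. Menguy [Me] constructed a four-dimensional limit with a point of infinite local topological type.

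For $0<\nu<1$, a **$\nu$-core** is a compact connected Riemannian manifold with $\operatorname{Ric}>0$ whose boundary is a unit round sphere with principal curvatures $>\nu$. Let $\mathcal C_n(\nu)$ be the class of closed $n$-manifolds $M$ such that $M$ minus an open disc carries a $\nu$-core metric.

Any finite family of manifolds with core metrics in the sense of [Bu1, R1] lies in some $\mathcal C_n(\nu)$. We show that $\mathcal C_n(\nu)$ is closed under connected sums (Corollary 7). We use the known fact that $\mathbb CP^2$ and $S^2\times S^k$, $k\ge2$, have core metrics [Pe, R2].

**Theorem 1.** *Let $N=n+1\ge4$ and $0<\nu<1$. There are a compact non-collapsed limit $Y$ of closed $N$-manifolds with $\operatorname{Ric}>0$ and a Cantor set $E\subset Y$, with $Y\setminus E$ smooth, such that:*

1. *$\dim_HE=N-2$.*
2. *If $n\ge4$, then for every $M\in\mathcal C_n(\nu)$ there are a Riemannian metric on $M$ with one conical singularity, and a smooth Riemannian metric on $M\#(-M)$, whose cones are tangent cones of $Y$ at every point of $E$.*
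3. *Every $y\in E$ has a tangent cone $\mathbb R^{N-2}\times C(S^1)$, and $Y$ is not locally contractible at $y$.*

**Theorem 2.** *For $n\ge4$ and $0<\nu<1$ there is a complete $(n+1)$-manifold with $\operatorname{Ric}>0$ and Euclidean volume growth such that every $M\in\mathcal C_n(\nu)$ is homeomorphic to the cross section of one of its asymptotic cones.*

For $n\geq 4$ and small $\nu$, the class $\mathcal C_n(\nu)$ contains $\#_k(S^2\times S^{n-2})$ for all $k$. The cones over these manifolds are distinguished by their local homology at the vertex. Theorem 1 therefore has the following consequences.

- Infinitely many homeomorphism types of tangent cones occur at a single point.
- The Colding–Naber conjecture fails in every dimension $N\ge5$. The value $\dim_H\mathcal{NH}=N-2$ is the largest possible by [CC], and the range $N\ge5$ is optimal by [BPS].
- The codimension-four manifold conjecture fails in every dimension $N\ge4$. This happens even though every point of $Y$ has a tangent cone splitting off $\mathbb R^{N-2}$.

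We make no claim about infinite families without a common $\nu$.

The space is assembled from two kinds of pieces, each of which changes the volume ratio arbitrarily little. The first branches a round sphere into many round spheres (§3). The second passes from a sphere to $M\#(-M)$ and back, below a volume threshold independent of $M$ (§4). A branching scheme with slowly increasing volume ratio appears in dimension three in [HHL]. Other borrowed ideas are credited where they are used.

## 2. Blocks and necks

In dimension $d$,
$$\operatorname{Ric}_{e^{2\varphi}g}=\operatorname{Ric}_g-(d-2)(\nabla^2\varphi-d\varphi^2)-(\Delta\varphi+(d-2)|d\varphi|^2)g.\tag{1}$$
A principal curvature $\kappa$ with unit normal $\mathbf n$ becomes $e^{-\varphi}(\kappa+\partial_{\mathbf n}\varphi)$. In particular, if $|\varphi|+|d\varphi|\le\delta$ and $\nabla^2\varphi\le\delta g$, then a lower Ricci bound drops by at most $O(\delta)$.

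The Ricci tensor of $g+F^2d\theta^2$ has no mixed terms, and its horizontal and vertical parts are
$$\operatorname{Ric}_g-\nabla^2F/F,\qquad-\Delta F/F.\tag{2}$$

Let $\omega_k=\operatorname{vol}S^k$. For a closed connected $k$-manifold $X$ with $\operatorname{Ric}>0$, define the scale-invariant number
$$\Theta(X)=\Big(\frac{\min\operatorname{Ric}}{k-1}\Big)^{k/2}\frac{\operatorname{vol}X}{\omega_k}.$$
Write $X\sim_VX'$ if, up to homothety, $X$ and $X'$ are joined by a path of metrics with $\Theta>V$.

A **block** is a compact connected $(k+1)$-manifold with $\operatorname{Ric}>0$ and a distinguished *outer* boundary component. The other boundary components are *holes*. We use the normal pointing out of the block on the outer boundary, and into the block on holes. The *slopes* of a boundary component $\Sigma$ are its principal curvatures multiplied by $(\operatorname{vol}\Sigma/\omega_k)^{1/k}$.

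A block has **type $(V,V')$** if all outer slopes are $>V^{1/k}$ and all slopes of holes are $<V'^{1/k}$. Boundaries are named up to homothety.

We use Perelman's gluing theorem ([Pe, §4], [BWW, §2]): *if two manifolds with $\operatorname{Ric}>0$ are glued along isometric compact boundary components whose outward second fundamental forms have positive sum, then the metric can be smoothed keeping $\operatorname{Ric}>0$.* The smoothing is arbitrarily $C^0$-small and is supported in an arbitrarily thin collar. It operates in the normal variable, so it respects isometric involutions.

Consequently, after scaling, a block of type $(V',V'')$ can be glued into a matching hole of a block of type $(V,V')$.

The next lemma is a finite version of [CN, Lemma 2.1].

**Lemma 3 (necks).** *If $X\sim_{V'}X'$ and $0<V<V'$, there is a cylindrical block of type $(V,V')$ with outer boundary $X$ and hole $X'$. It inherits any isometric involution of the path.*

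*Proof.* Let $g_s$, $0\le s\le1$, be a smooth path from $X'$ to $X$, scaled to have volume $\omega_k$. Then $\operatorname{Ric}_{g_s}>(k-1)V'^{2/k}$. By Moser's argument we may assume that the volume form is independent of $s$. Using gradient vector fields makes this step equivariant.

Choose an affine, strictly decreasing $h:[0,1]\to(V^{1/k},V'^{1/k})$ and consider
$$dr^2+f^2g_s,\qquad s=L^{-1}\log r,\quad f=rh(s),\quad1\le r\le e^L.$$
The slices have shape operator $(f'/f)I+(Lr)^{-1}B$, where $B=\frac12g_s^{-1}\partial_sg_s$ is trace-free. By the Riccati, Codazzi and Gauss equations, the radial, mixed and tangential parts of $r^2\operatorname{Ric}$ are
$$\frac{k|\dot h|}{hL}-\frac{|B|^2}{L^2},\qquad O(L^{-1}),\qquad h^{-2}\operatorname{Ric}_{g_s}-(k-1)+O(L^{-1}).$$
This is positive definite for large $L$. The slopes are $h+O(L^{-1})$. ∎

## 3. Branching

Write points of $\mathbb R^d=\mathbb R^{d-2}\times\mathbb R^2$ as $(x,te^{i\theta})$. Put $r=(|x|^2+t^2)^{1/2}$ and $w=t/r$. Let $g_0=dx^2+dt^2$ on the half-space $\{t\ge0\}$.

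**Proposition 4.** *Let $d\ge4$, $0<V<V'<1$ and $0<\alpha\le1$. There are $c_1,c_2,C,\rho_0>0$ with the following property. For $\rho\le\rho_0$ and every $4\rho$-separated set $\Lambda\subset\{|x|\le1/8\}\subset\mathbb R^{d-2}$, there is a block $B$ of type $(V,V')$, diffeomorphic to a standard $d$-disc with one hole for each $q\in\Lambda$, such that:*

**(a)** *The outer boundary is round of radius $c_1$, the holes are round of radius $c_2\rho^{1+\alpha}$, and $\operatorname{diam}B\le C$.*

**(b)** *There is a $C$-Lipschitz map $B\to\mathbb R^d$ that is constant near the outer boundary and equals $q$ near the hole labelled $q$.*

**(c)** *Each hole is surrounded by its own annulus $\{\rho^{1+\alpha}\le r\le\rho\}$ with metric $e^{2\varphi}(g_0+F^2d\theta^2)$, where $|\varphi|\le\alpha$ and $Vt\le F\le V't+\rho^{1+\alpha}$. The part of $B$ enclosed by this annulus has diameter at most $C\rho^{1+\alpha}$.*

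**(d)** *If $\Lambda=\{\pm q\}$, then $B$ has a reflection symmetry exchanging the two holes.*

We first construct a metric with a cone singularity along $t=0$. Two lemmas allow us to smooth it and to attach necks.

### 3.1. Smoothing

By (1) and (2), for $e^{2\varphi}(g_0+F^2d\theta^2)$ the tensor $F\operatorname{Ric}$, measured in $g_0+F^2d\theta^2$, has horizontal and vertical parts
$$\begin{gathered}-\nabla^2F-(d-2)F(\nabla^2\varphi-d\varphi^2)-Sg_0,\qquad-\Delta F-(d-2)\langle dF,d\varphi\rangle-S,\\ S=F\Delta\varphi+\langle dF,d\varphi\rangle+(d-2)F|d\varphi|^2.\end{gathered}\tag{3}$$
All operators here are those of $g_0$.

Call smooth functions $(\varphi,\mu)$ of $(x,t)$ *admissible* if:

- $0<\mu<1$;
- (3) is positive definite for $F=t\mu$, including at $t=0$;
- at $t=0$ we have $\varphi_t<0$, $\mu_t<0$ and $|d_x\mu|^2<\mu\mu_t\varphi_t$.

Given a smooth function $\varepsilon(x,t)>0$ that is even in $t$, put
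$$\tau=\sqrt{t^2+\varepsilon^2},\quad\tilde\varphi=\varphi(x,\tau),\quad\tilde\mu=\mu(x,\tau),\quad F=t\Big(\tilde\mu+(1-\tilde\mu)\frac\varepsilon\tau\Big).\tag{4}$$
The functions $\tilde\varphi$ and $F/t$ are even in $t$, and $F/t=1$ at $t=0$. Thus $\tilde G=e^{2\tilde\varphi}(g_0+F^2d\theta^2)$ is smooth across the axis.

**Lemma 5.** *Suppose $(\varphi,\mu)$ is admissible near a compact set $U$. There is $\varepsilon_1>0$ such that $\tilde G$ has $\operatorname{Ric}>0$ over $U$ whenever $\varepsilon+|d\varepsilon|+|\nabla^2\varepsilon|+|\varepsilon_t|/t\le\varepsilon_1$ on $U$.*

*Proof.* For any fixed $t_0>0$, the change on $\{t\ge t_0\}$ is $C^2$-small. So we consider small $t>0$, and let $o(1)$ refer to $t+\varepsilon_1\to0$. The functions $\varphi,\mu$ and their derivatives are evaluated at $(x,\tau)$.

Put $c=t/\tau$, $s=\varepsilon/\tau$, $P=t\varepsilon/\tau$ and $T=t-P$. Then $F=P+\tilde\mu T$ and $0\le T,F\le c\tau$. As functions of $(t,\varepsilon)$, $P$ is concave and $\tau$ is convex. Hence
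$$dP=s^3dt+c^3d\varepsilon,\qquad\nabla^2P\le c^3\nabla^2\varepsilon,\qquad\nabla^2\tau\ge s\nabla^2\varepsilon.$$
Since $\mu_t,\varphi_t<0$, the Hessians of $\tilde\mu$ and $\tilde\varphi$ are bounded above. Also $1-s^3\le\frac32c^2$. Therefore
$$\begin{aligned}\nabla^2F&=(1-\tilde\mu)\nabla^2P+2\,d\tilde\mu\,dT+T\nabla^2\tilde\mu\\&\le2(1-s^3)\,dt\,(d_x\mu+c\mu_t\,dt)+c\,o(1)g_0.\end{aligned}$$
The first term in the last line has nonpositive trace. Completing the square shows that its eigenvalues are at most
$$\frac{(1-s^3)|d_x\mu|^2}{2c|\mu_t|}\le\tfrac34c\,\mu|\varphi_t|.$$
Next, $dF=(\mu+(1-\mu)s^3)dt+c\,o(1)$ and $\partial_t\tilde\varphi=c(\varphi_t+o(1))$. So
$$\langle dF,d\tilde\varphi\rangle\le-c\,\mu|\varphi_t|+c\,o(1).$$
Formula (3) now gives $F\operatorname{Ric}\ge c(\frac14\mu|\varphi_t|-o(1))$. Thus $\operatorname{Ric}$ is at least a positive constant times $1/\tau$. This bound extends to the axis by continuity. ∎

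**Lemma 6.** *There is $C_0=C_0(d)\geq 2$ with the following property. Let $\mu_0,\delta>0$ and $0<\eta\le\mu_0/C_0$. Let $\phi,\mu$ be smooth functions on $[0,2]$ with*
$$\mu_0\le\mu\le1,\quad\mu'\le0,\quad|\mu'|,|\mu''|\le\eta\mu,\quad\phi'\le-\delta,\quad|\phi|,|\phi'|,|\phi''|\le\eta.$$
*Let $\varepsilon>0$ be a constant that is small in terms of $d,\mu_0,\delta,\eta$. Let $w$ be the height function on the hemisphere $S^{d-2}_+$, and put $\tau=\sqrt{w^2+\varepsilon^2}$. Then*
$$g=e^{2\phi(\tau)}(g_{S^{d-2}_+}+\psi^2d\theta^2),\qquad\psi=w\big(\mu(\tau)+(1-\mu(\tau))\varepsilon/\tau\big),$$
*is joined to the round metric by $O(d-2)$-invariant metrics with $\Theta\ge e^{-C_0\eta}\operatorname{vol}(g)/\omega_{d-1}$.*

*Proof.* Write $\psi=w-(1-\mu(\tau))T$, where $T=w(1-\varepsilon/\tau)$ is increasing and convex in $w$. Differentiating gives $\psi''\le\eta\psi$. For $\lambda=w\psi'/\psi$ it gives
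$$1\ge\lambda\ge\frac{\mu}{\mu+(1-\mu)\varepsilon/\tau}-\eta\ge\max\Big(\frac{\mu_0}2,\ 1-\eta-\frac{\varepsilon}{\mu_0\tau}\Big).$$
Since $\nabla^2w=-wg_{S^{d-2}_+}$, formula (2) gives $\operatorname{Ric}\ge(d-2)\lambda-\eta$ for the metric in parentheses.

In that metric, the Hessian of $\phi(\tau)$ is at most $2\eta$ horizontally. Its vertical entry is $(1-w^2)\lambda\phi'/\tau\le0$. By (1), and measured in the same metric,
$$\operatorname{Ric}_g\ge d-2-C(d)\eta+\frac1\tau\Big(\frac{(1-w^2)\mu_0\delta}2-\frac{(d-2)\varepsilon}{\mu_0}\Big).$$
For small $\varepsilon$, the last term is nonnegative where $w\le1/2$ and is at least $-\eta$ elsewhere.

Deform $\mu$ linearly to $1$. This preserves the hypotheses, does not decrease the volume, and ends with $\psi=w$. Then deform $\phi$ linearly to $0$; during this step $\lambda=1$. Along the whole path, $\operatorname{Ric}\ge d-2-C(d)\eta$ and the volume is at least $e^{-C(d)\eta}\operatorname{vol}(g)$. ∎

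### 3.2. Proof of Proposition 4

Fix $\beta\in(V,V')$. Write $\mu=\beta(1+m)$, $u=(\varphi,m)$ and, pointwise, $\|u\|=|du|+t|\nabla^2u|$. For $F=t\mu$ and $|m|\le\frac12$, expression (3) divided by $\mu$ equals
$$L(u)+O\big((|m|+t\|u\|)\|u\|\big),\tag{5}$$
where $L$ is linear, with horizontal and vertical parts
$$-\nabla^2(tm)-(d-2)t\nabla^2\varphi-(t\Delta\varphi+\varphi_t)g_0,\qquad-\Delta(tm)-(d-1)\varphi_t-t\Delta\varphi.$$
Let $\ell(u)$ be the least eigenvalue of $L(u)$. At points with $t=0$, take instead the minimum of this number and the least eigenvalue of
$$-m_t\,dt^2-\varphi_t\,dx^2+4\,dt\,d_xm.\tag{6}$$
Positivity of (6) implies the third admissibility condition. The function $\ell$ is superadditive and positively homogeneous, and $|\ell(u)|\le C\|u\|$.

**Step 1: a solution near one hole.** Put $A_1=C_0+3$ and
$$u_*=(\varphi_*,m_*)=r^{-p}\big(A_1/p-pw,\ A_2-w\big).$$
We claim that, for $A_2$ large and then $p\in(0,\frac12]$ small, both depending only on $d$,
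$$\ell(u_*)\ge\tfrac p2\,r^{-1-p}.\tag{7}$$
By homogeneity we may work at $r=1$. There are three contributions to $L(u_*)$.

First, $tm_*=r^{1-p}y(w)$ with $y=A_2w-w^2$. For $v=v_r\partial_r+v'$ with $v'\perp\partial_r$,
$$\begin{aligned}-\nabla^2(tm_*)(v,v)&=p(1-p)yv_r^2+2py'v_r\,dw(v')+2\,dw(v')^2-(w^2-py)|v'|^2\\&\ge\tfrac12\big(p(A_2-1)w-p^2A_2^2\big)v_r^2-w|v'|^2.\end{aligned}$$
The first line also gives $-\Delta(tm_*)\ge-(d-2)w$.

Second, the term $A_1r^{-p}/p$ contributes $-(d-1)pA_1w$ in the radial direction. It contributes $(2d-4-p)A_1w$ in all other directions, including the vertical one.

Third, the term $-ptr^{-1-p}$ contributes at least $p-C(d)pw$ in every direction.

Choose $A_2$ with $(A_2-1)/2\ge(d-1)A_1+C(d)$. Then choose $p$ with $C(d)p\le1$ and $16A_2^2p\le1$. The three contributions sum to at least $p/2$. The form (6) equals $dt^2+p\,dx^2-4A_2p\,dt\,dr$, which is also at least $p/2$. This proves (7).

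**Step 2: a background solution.** Put $\gamma=p\alpha$. Fix a smooth cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\rho\le\varrho_1$, define on $\{r\le2\}$
$$\xi=t+\varrho_1+(\rho-\varrho_1)\chi(4r),\qquad b=\xi^\gamma,\qquad u_0=(-b,\,-d\cdot b).$$
Primes on $b$ denote $\xi$-derivatives. We have $t|b''|\le b'$ and $tb''+b'\ge\gamma b'$. If $\xi-t$ were constant, the two parts of $L(u_0)$ would be
$$\big(d(2b'+tb'')+(d-2)tb''\big)dt^2+(tb''+b')g_0,\qquad d(2b'+tb'')+(d-1)b'+tb''.$$
Both would be at least $\gamma b'$, and so would (6). The derivatives of $\xi-t$ cause errors $O(\varrho_1b')$. We can therefore fix $\varrho_1$ so small that
$$\ell(u_0)\ge\tfrac12\gamma^2\xi^{\gamma-1},\qquad\|u_0\|\le C\xi^{\gamma-1}.\tag{8}$$

**Step 3: superposition.** Let $r_q$ be the distance to $(q,0)$, and let $r_*=\kappa\rho^{1+\alpha}$ with $\kappa\le1/4$. Define
$$\bar u=\Big(1-\sum_q\chi\big(\tfrac{r_q}{2r_*}\big)\Big)u_0+\sum_q\chi\big(\tfrac{r_q}\rho\big)\,u_*\Big(\frac{x-q}{r_*},\frac t{r_*}\Big)$$
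on $\{r\le2,\ r_q\ge r_*/2\text{ for all }q\}$. We check the two cutoff regions.

- On $\rho\le r_q\le2\rho$, the second summand has norm $\|\cdot\|\le C\kappa^p\rho^{\gamma-1}$. For a fixed small $\kappa$, this is absorbed by (8).
- On $r_q\le4r_*$, the first summand has norm at most $C\rho^\gamma/r_*$. For small $\rho$, this is absorbed by the rescaled form of (7).

Elsewhere the estimates (7) and (8) simply add. Thus, with constants independent of $\rho$ and $\Lambda$,
$$\ell(\bar u)>0,\qquad\ell(\bar u)\ge c\|\bar u\|,\qquad|\bar u|+t\|\bar u\|\le C.$$
By (5), $u=\sigma\bar u$ is admissible for all small $\sigma>0$, uniformly in $\rho$ and $\Lambda$. We may also assume $|\varphi|\le\alpha$ and $V<\mu<V'$.

**Step 4: smoothing.** Let $\mathcal U=\{r\le1,\ r_q\ge r_*\text{ for all }q\}$. Consider the collars $\{3/4\le r\le1\}$ and $\{r_*\le r_q\le3r_*/2\}$. Near them, after rescaling the inner ones by $1/r_*$, the pair $u$ is independent of $\rho$ and $\Lambda$.

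Apply (4) with $\varepsilon=\varepsilon_0r$ near $r=1$, with $\varepsilon=\varepsilon_0r_q$ near $r_q=r_*$, and with $\varepsilon$ equal to a constant $\varepsilon'\le\varepsilon_0r_*$ off the collars. Interpolate using fixed radial cutoffs.

On the rescaled collars, Lemma 5 applies for all small $\varepsilon_0$, independently of $\rho$, $\Lambda$ and $\varepsilon'$. On the rest of $\mathcal U$ it applies once $\varepsilon'$ is small enough. We obtain a smooth metric with $\operatorname{Ric}>0$. Up to scale, its boundary metrics and second fundamental forms are **independent of $\rho$ and $\Lambda$**.

**Step 5: necks.** Near each boundary component, $\varepsilon/\tau$ is constant along rays from its centre.

The outer boundary therefore has principal curvatures $1+O(\sigma)$. Its volume is $(\beta+O(\sigma+\varepsilon_0))\omega_{d-1}$, and Lemma 6 applies to it with $\eta=O(\sigma)$. Fix $V_1\in(V,\beta)$. If $\sigma$ and then $\varepsilon_0$ are small, we can attach on the outside a neck of type $(V,V_1)$ with round outer boundary.

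At a hole, rescale by $1/r_*$ and put $R=(1+\varepsilon_0^2)^{1/2}$. After removing a constant conformal factor, the induced metric $g$ is that of Lemma 6, with $\eta=\sigma$, $\mu_0=\beta$, $\delta=p\sigma/2$ and
$$\phi=-p\sigma R^{-1-p}\tau,\qquad\mu=\beta(1+\sigma A_2R^{-p}-\sigma R^{-1-p}\tau).$$
The functions $\tilde\varphi$ and $\tilde\mu-\beta>0$ are homogeneous of degree $-p$. For small $\varepsilon_0$, it follows that $\partial_r\tilde\varphi\le-(A_1-1)\sigma$ and $\partial_rF/F\le1$ on the hole. Its principal curvatures are thus at most
$$e^{\sigma}\big(1-(A_1-1)\sigma\big)\le e^{-(C_0+1)\sigma}.$$
Choose $V_2<V_3$ strictly between $e^{-(C_0+1)\sigma}\operatorname{vol}(g)/\omega_{d-1}$ and $e^{-C_0\sigma}\operatorname{vol}(g)/\omega_{d-1}$. Both are close to $\beta$, so $V_3<V'$. By Lemmas 6 and 3 we can attach a neck of type $(V_2,V_3)$ ending in a round hole.

The necks do not depend on $\rho$ or $\Lambda$ up to scale, and the metric on $\mathcal U$ is uniformly bi-Lipschitz to the Euclidean one. This gives (a) and, together with (4), also (c).

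For (b), modify the identity of $\mathbb R^d$ within $r_q\le4r_*$ so that it collapses $r_q\le2r_*$ to $q$. Multiply by $\chi(4r)$, and extend by constants over the necks. For (d), every step is equivariant. ∎

**Corollary 7.** *For $n\ge4$, the class $\mathcal C_n(\nu)$ is closed under connected sums.*

*Proof.* Finitely many $\nu$-cores are all $\nu'$-cores for some $\nu'\in(\nu,1)$. Glue them into the holes of an $n$-dimensional branching block of type $(\nu^{n-1},\nu'^{\,n-1})$. ∎

Without control of $\nu$, this is due to Burdick [Bu2].

## 4. Changing the topology

Throughout this section $n\ge4$. For $0<a<1$, let
$$S_a=\big([0,\pi]\times S^{n-1},\ dr^2+a^2\sin^2r\,g_{S^{n-1}}\big).$$
A *cone point of parameter $a$* is a point with a neighbourhood homothetic to a neighbourhood of a pole of $S_a$. For spaces with cone points, $\operatorname{Ric}$ and $\Theta$ refer to the smooth part. The least Ricci eigenvalue of $S_a$ is $n-1$ at every point, and $\Theta(S_a)=a^{n-1}$.

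### 4.1. Capping a cone point

We use an explicit form of the shrinking construction in [CN, §4] and [R1, Lemma 3.4].

Let $K$ be a $\nu$-core and $a\le\nu$. By gluing on a collar and rescaling, we may assume that $K$ ends in a collar
$$dl^2+k(l)^2g_{S^{n-1}},\quad|l|\le l_0,\qquad k(0)=1,\quad k''<0,\quad\nu<k'<1.$$
For small $\varepsilon>0$, let $r_0$ be the small solution of $a\sin r_0=\varepsilon$. Put $r=r_0+\varepsilon l$, $f_1=\varepsilon k(l)$ and $f_2=a\sin r$. Define
$$f=\tfrac12\Big(f_1+f_2-\varepsilon\,\Phi\big((f_1-f_2)/\varepsilon\big)\Big).$$
Here $\Phi$ is smooth, even and convex, and $\Phi(x)=|x|$ for $|x|\ge(\min k'-\nu)l_0/2$.

Then $f=f_1$ for $l\le-l_0/2$, and $f=f_2$ for $l\ge l_0/2$. For small $\varepsilon$ we have $f_i''\le-f_i$. Since $f\le\min(f_1,f_2)$, and $f''$ is at most a convex combination of $f_1''$ and $f_2''$, we get $f''\le-f$. Also $f'>0$ and $f^2+f'^2\le1$.

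Thus $dr^2+f^2g_{S^{n-1}}$ joins $\varepsilon^2g_K$ to $S_a$, and the result has $\operatorname{Ric}\ge n-1$. We call this *capping with $K$ at size $\varepsilon$*. It has the following properties.

- It does not lower the minimum of $\operatorname{Ric}$.
- The permitted sizes depend only on $a$, the collar, and a positive lower Ricci bound for $K$.
- It changes a region whose diameter and volume tend to $0$ with $\varepsilon$.
- It depends smoothly on $a$ and $\varepsilon$.

In particular, a compact smooth path of metrics with cone points and $\Theta>V$ still has $\Theta>V$ after capping at any sufficiently small size. We write $S_a(K,K')$ for $S_a$ with its poles capped by $K$ and $K'$ at the same size.

### 4.2. A pair of pants

**Lemma 8.** *Let $K_0,K_1,K_2$ be $a$-cores and let $0<V<a^{n-1}$. There are $V<V_1<V_2<a^{n-1}$ such that, for all small cap sizes, there is a block of type $(V,V_1)$ with two holes and the following boundaries. The outer boundary is $\sim_{V_2}S_a(K_0,K_2)$. The holes are $\sim_{V_2}S_a(K_0,K_1)$ and $\sim_{V_2}S_a(K_1,K_2)$.*

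*Proof.* Let $w$ be the height function on $S^2_+$, and let
$$G=g_{S^2_+}+a^2w^2g_{S^{n-1}}.$$
This space is singular along the equator. About each point of the equator it is the spherical suspension of $S_a$. So it has $\operatorname{Ric}\ge n$, and a sphere of radius $R$ about such a point is homothetic to $S_a$, with slopes $a^{(n-1)/n}\cos R$.

Parametrize the equator by arclength. From the ball of radius $R$ about $0$, remove the balls of radius $R/4$ about $\pm R/2$. Choose $R$ small, and then $V_1,V_2$, so that
$$V<a^{n-1}\cos^nR<a^{n-1}\cos^n(R/4)<V_1<V_2<a^{n-1}.$$
Three singular arcs remain: $[-R,-3R/4]$, $[-R/4,R/4]$ and $[3R/4,R]$. Each joins two boundary spheres. It is the **shorter** of the two arcs of the equator in the region between those spheres.

Fix one arc. The metric $w^{-2}g_{S^2_+}$ is hyperbolic, and the two spheres correspond to ultraparallel geodesics. Choose log-polar coordinates in the upper half-plane in which this metric is $(ds^2+dr^2)/\sin^2r$, the two geodesics are level sets of $s$, and the arc lies in $r=0$.

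The function $1/w$ is the hyperbolic cosine of the hyperbolic distance to the pole of $S^2_+$. The distance formula in the upper half-plane therefore gives
$$G=\Omega^{-2}(ds^2+g_{S_a}),\qquad\Omega=\frac{\sin r}w=h(s)+B\cos r,$$
with $B$ constant and $h>|B|$. The arcs at $r=0$ and $r=\pi$ have lengths $\int ds/(h+B)$ and $\int ds/(h-B)$. Ours is the shorter one, so $B\ge0$.

For small $\delta>0$, choose a logarithmic cutoff $\zeta(r)\in[0,1]$ with $\zeta=1$ near $0$, $\zeta=0$ for $r\ge\delta$, and $|r\zeta'|\le\delta$. Define $b(r)$ by $b'=\zeta\sin r$ and $b=0$ for $r\ge\delta$. In the metric $ds^2+g_{S_a}$,
$$|b|,|db|\le\delta,\qquad\nabla^2b\ge-\delta.$$
Moreover, $\cos r+b$ is constant near $r=0$.

Replace $\Omega$ by $\Omega+\lambda Bb$, where $0\le\lambda\le1$. This is a conformal change with $\varphi=-\log(1+\lambda Bb/\Omega)$. Because $B\ge0$, we have $|\varphi|+|d\varphi|\le C\delta$ and $\nabla^2\varphi\le C\delta$, both in the total space and on the boundary spheres.

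Do this for all three arcs; the supports are disjoint for small $\delta$. By (1), for small $\delta$ and all $\lambda$, the total space has $\operatorname{Ric}>0$, the slope inequalities persist, and each boundary has $\Theta>V_2$.

Near a pole, each boundary metric has the form $(A'+B'\cos r)^{-2}g_{S_a}$, with constants $A'>B'\ge0$. A Möbius change of $r$ identifies this with $(A'^2-B'^2)^{-1}g_{S_a}$. So the poles remain cone points of parameter $a$ for all $\lambda$.

At $\lambda=1$, the conformal factor near each arc depends only on $s$. There the metric is a warped product over an interval, with fibre a neighbourhood of a pole of $S_a$. Along the $i$-th arc, cap this fibre with $K_i$. The old fibre had least Ricci eigenvalue $n-1$, and the new one has $\operatorname{Ric}\ge n-1$. Hence the warped product still has $\operatorname{Ric}>0$. The principal curvatures of its slices are unchanged.

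For small cap sizes, the result is the required block. Capping the boundary paths $0\le\lambda\le1$ gives the stated equivalences. ∎

### 4.3. A uniform filling

The next lemma makes Reiser's filling of a double [R1, Proposition 3.2] uniform in the core.

**Lemma 9.** *Let $X^n$ be closed, with $\operatorname{Ric}>0$ and exactly two cone points, of parameter $\nu$. Suppose they are exchanged by an isometric reflection in a separating hypersurface $H$. Then there is $v>0$ with the following property. For every $\nu$-core $K$ and all sufficiently small sizes, depending on $K$, the symmetric capping of $X$ with $K$ is $\sim_v$ the boundary of a block without holes whose slopes exceed $v^{1/n}$.*

*Proof.* Let $X_+$ be one half of $X$, with cone point $q$. Let $r$ be the distance to $q$, and scale so that $X$ is isometric to $S_\nu$ near $q$. Let $z$ be the signed distance to $H$, positive in $X_+$.

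*Preparing $H$.* Since $H$ is totally geodesic, $\nabla^2z=O(z)$. Make a conformal change by an even function $\varphi(z)$ supported near $H$, with $\varphi'=-Az\zeta(|z|)$. Here $\zeta$ is the logarithmic cutoff used above.

For large $A$, the level sets with small $z>0$ become convex. Given $A$, we have $|\varphi|+|d\varphi|\le C\delta$ and $\nabla^2\varphi\le C\delta$. So for small $\delta$ the path $e^{2\lambda\varphi}g$, $0\le\lambda\le1$, has $\operatorname{Ric}>0$. This path is independent of $K$. We may therefore assume that $\nabla^2z\le0$ for $0\le z\le z_0$, that is, the nearby level sets of $z$ are convex as seen from the interior of $X_+$.

*A singular filling.* Choose a smooth odd function $F_0(z)$ with $F_0'(0)=1$, $F_0'''(0)<0$ and $F_0''<0$ on $(0,z_0)$, which is constant for $z\ge z_0$.

There is a function $h$ on $X_+\setminus\{q\}$ that has no critical points and equals $r$ near $q$. To obtain it, take a Morse function and push its critical points across $H$. For large $A'$, the function $-e^{A'h}$ is strictly superharmonic. Cut it off within $\{z<z_0/2\}$ to get a function $u$ that vanishes near $H$.

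For small $\sigma>0$, put $F=F_0+\sigma u$ and
$$W=\big(X_+\times[0,\pi],\ g+F^2d\theta^2\big),$$
with the intervals over $H$ collapsed. By reflection symmetry, $W$ is a smooth manifold with boundary away from $\{q\}\times[0,\pi]$. Its boundary is totally geodesic and isometric to $X$.

We have $\nabla^2F_0\le0$, and $-\Delta F_0/F_0>0$ for $z<z_0$. Near $q$ we have $\nabla^2u\le0$ and $\Delta u\le-A'^2$. So (2) gives $\operatorname{Ric}_W\ge c>0$ for a fixed small $\sigma$.

*Inserting $K$.* The collar coordinate $l$ of $K$ satisfies $\Delta l>0$. Extend it from $\{l\ge-l_0/2\}$ to a function $\bar l$ on $K$ with $\Delta\bar l>0$. To do this, first flatten $l$ convexly to a constant at $l=-l_0$. Then add a small multiple of a solution of $\Delta l_1=1$, cut off in $-3l_0/4<l<-l_0/2$.

Cap $q$ with $K$ at size $\varepsilon$. Extend $r$ by $r_0+\varepsilon\bar l$, and extend $u$ by $-e^{A'r}$. This makes $W$ smooth.

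On the warped part of the cap we still have $|dr|=1$ and $\nabla^2r\ge0$. So there, as outside the cap, $\operatorname{Ric}_W\ge c$ and $|dF|\le C$, with constants independent of $K$ and $\varepsilon$.

On the rest of the cap,
$$|dF|\le C_K,\quad|\nabla^2F|\le C_K/\varepsilon,\quad-\Delta F\ge c_K/\varepsilon,\quad\operatorname{Ric}_g\ge c_K/\varepsilon^2.$$
Hence $\operatorname{Ric}_W\ge c_K'/\varepsilon$ there for small $\varepsilon$.

*Making the boundary convex.* The function $\phi=-F_0\sin\theta$ is smooth on $W$ and vanishes on $\partial W$. Its outward normal derivative is $F_0/F\ge1$. Its $C^2$-norm is bounded independently of $K$ and $\varepsilon$, except over the last region, where it is at most $C_K$.

By (1), there is $\sigma'>0$, independent of $K$, such that the conformal factor $e^{2\sigma'\phi}$ preserves $\operatorname{Ric}>0$ once $\varepsilon$ is small. The boundary metric is unchanged, and its principal curvatures are now at least $\sigma'$. Its volume tends to $\operatorname{vol}X$ as $\varepsilon\to0$. This gives $v$. ∎

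### 4.4. From a sphere to $M\#(-M)$ and back

For $X$ as in Lemma 9, let $X(K;\varepsilon,\varepsilon')$ be the result of capping its two cone points with mirror copies of $K$, at sizes $\varepsilon$ and $\varepsilon'$.

**Proposition 10.** *Given $n\ge4$ and $0<\nu<1$, there are such a metric $X$ on $S^n$ and a number $v_*\in(0,1)$ with the following property. For every $\nu$-core $K$ there is $\varepsilon_K>0$ such that, for $0<\varepsilon\le\varepsilon_K$, the manifold $X'=X(K;\varepsilon_K,\varepsilon)$ has $\Theta>v_*$. Moreover, for all $0<V<V'<v_*$ there exist:*

- *a block of type $(V,V')$ with round outer boundary and one hole $X'$;*
- *a block of type $(V,V')$ with outer boundary $X'$ and one round hole.*

*Proof.* Put $a_0=\nu/2$. Take a symmetric $n$-dimensional branching block with two holes, of type $(a_0^{n-1},(3\nu/4)^{n-1})$. Fill both holes symmetrically with small polar balls of $S_\nu$. The resulting disc $Z$ is, after scaling, an $a_0$-core with two cone points.

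Let $D$ be a spherical cap that is an $a_0$-core, and put $X=S_{a_0}(D,Z)$. We choose the cap size $\varepsilon_*$ so that all smaller sizes are permitted and leave more than half the volume of $S_{a_0}$ untouched. The reflection of $Z$ acts linearly on $\partial Z$, so it extends to $X$.

The manifold $S_{a_0}(D,D)$, capped at size $\varepsilon_*$, is rotationally symmetric with positive curvature. Rescale it to have length $\pi$ and interpolate its warping function linearly with $\sin r$. This is a path of positively curved metrics ending at the round one. Choose $v_*$ smaller than the minimum of $\Theta$ on this path, than $a_0^{n-1}/2$, and than the number $v$ from Lemma 9.

Given $K$, choose $\varepsilon_K$ small enough for capping and for Lemma 9. Let $P$ be $Z$ with both cone points capped by $K$ at size $\varepsilon_K$. It has the same collar and lower Ricci bound as $Z$. At size $\varepsilon_*$ we have $S_{a_0}(D,P)=X(K;\varepsilon_K,\varepsilon_K)$.

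Choose $V<V_0<a^{n-1}<V'$. For any $V_2<a^{n-1}$ and all small cap sizes,
$$S_a(D,D)\sim_{V_2}S^n,\qquad S_a(D,P)\sim_{V_2}X(K;\varepsilon_K,\varepsilon_K)\sim_{V_2}X'.\tag{9}$$
To see this, first increase $a$ to $a_0$. Then increase the cap size to $\varepsilon_*$. Finally, follow the fixed path above in the first case, and shrink one copy of $K$ in the second.

Apply Lemma 8, with $V_0$ in place of $V$, to the triple $(D,P,D)$ and to the triple $(D,D,P)$. In each case one hole is $\sim_{V_2}S_a(D,P)$. By (9) and Lemma 9, we can close this hole with a neck of type $(V_1,V_2)$ followed by a filling.

Attach a neck of type $(V,V_0)$ on the outside and a neck of type $(V_1,V_2)$ in the remaining hole, again using (9). The two triples give the two required blocks. ∎

If $K$ is $M$ minus a disc, then $X'$ is a smooth metric on $M\#(-M)$. As $\varepsilon\to0$, it converges in the Gromov–Hausdorff sense, and in volume, to a metric on $M$ with one cone point.

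## 5. Proof of Theorem 1

### Construction

Let $K_\sharp$ be a core for $S^2\times S^{N-2}$. Choose $V_\infty\in(0,1)$ so that the boundary slopes of $K_\sharp$ exceed $V_\infty^{1/n}$. If $n\ge4$, also require $V_\infty<v_*$.

For $n\ge4$, choose a $\nu$-core for each of the countably many diffeomorphism types in $\mathcal C_n(\nu)$. Let $(X_j)$ be a sequence in which, for each chosen $K$ and each $i\ge1$, the manifold $X(K;\varepsilon_K,\varepsilon_K/i)$ occurs infinitely often. Scale each $X_j$ to have volume $\omega_n$.

Generation $j$ consists of the following blocks. Their types are consecutive pairs from one sequence that increases strictly to $V_\infty$.

1. A branching block $B_j$ with $d=N$, $\alpha=1/j$ and $\Lambda_j=4\rho_j\mathbb Z^{N-2}\cap\{|x|\le1/8\}$.
2. A block from the round sphere to $X_j$, given by Proposition 10.
3. A cylinder $A_j=([1,L_j^2]\times X_j,\ dr^2+f^2g_{X_j})$. If its assigned type is $(h_0^n,h_1^n)$, we take $f=h_0r+(h_1-h_0)\sqrt r$.
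4. A block from $X_j$ to the round sphere, given by Proposition 10.

The cylinder is a block of the assigned type, because $f''<0$, $h_0<f'<h_1$ and $\Theta(X_j)>h_1^n$. For $N=4$, omit items 2–4.

Close the outer boundary of $B_1$ with a hemisphere. In each copy of $B_j$, fill one hole with $K_\sharp$. Into each of the other $N_j\ge c\rho_j^{-(N-2)}$ holes, glue items 2–4 followed by a copy of $B_{j+1}$.

We smooth the joins of generation $j$ in disjoint collars, changing lengths by a factor of at most $1+2^{-j}$. These factors do not affect the arguments below, and we suppress them. Let $Y^\circ$ be the resulting open manifold, let $Y$ be its completion, and put $E=Y\setminus Y^\circ$.

### Choice of scales

The constants $C_j$ of Proposition 4 and the blocks in items 2 and 4 do not depend on any $\rho_i$ or $L_i$. We shall arrange that:

$(*)$ the unscaled $B_j$, together with everything it encloses, has diameter at most $C_j+2$.

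Granting $(*)$ for $j+1$, the part enclosed by the end $r=1$ of the unscaled $A_j$ has diameter at most some $D_j$ that is independent of all $\rho_i$ and $L_i$. Put $L_j=j(D_j+2)$.

Then everything enclosed by one annulus from Proposition 4(c) in the unscaled $B_j$ has diameter at most $C_j'\rho_j^{1+1/j}$. If $R_j$ is the scale factor of the copies of $B_j$, with $R_1=1$, then
$$R_{j+1}=c_j\rho_j^{1+1/j}R_j.$$
The constants $C_j'$ and $c_j$ are independent of all $\rho_i$.

Put $m_j=(N_1\cdots N_{j-1})^{-1}$ and $s_{j+1}=(N-2)/(1+2/j)$. Choose the $\rho_j$ successively, so small that $N_j\geq 2$ and
$$C_j'\rho_j^{1/(2j)}\le\frac1j,\qquad(C_{j+1}+2)R_{j+1}\le2^{-j},\qquad m_{j+1}\le\Big(\frac{R_{j+1}}{C_{j+1}}\Big)^{s_{j+1}}.\tag{10}$$
The last condition can be met because $(1+1/j)s_{j+1}<N-2$. Now $(*)$ follows by downward induction from any finite stage.

It follows that $Y$ is compact and that each infinite branch of the construction determines a point of $E$. The maps of Proposition 4(b) extend to Lipschitz maps on $Y$ that are locally constant off the block. They separate distinct branches. Hence $E$ is a Cantor set.

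### Approximation by closed manifolds

Let $Y_j$ be obtained by stopping at the copies of $B_j$ and filling their holes with spherical caps. This is a closed manifold with $\operatorname{Ric}>0$.

The spaces $Y_j$ and $Y$ differ only in pieces of diameter at most $\delta_j=O(C_j'\rho_j^{1+1/j}R_j)$. By Proposition 4(c) and (10), distinct pieces are at distance at least $c\rho_jR_j\ge c'j\delta_j$ for large $j$.

A path of length $l$ therefore meets at most $1+l/(c'j\delta_j)$ pieces. Replace it, between its first entry into and its last exit from each piece, by a path in the other space. This adds at most $\delta_j+l/(c'j)$ to its length. Thus $Y_j\to Y$.

The $Y_j$ have bounded diameter and contain a common open set. So the convergence is non-collapsed.

### Tangent cones and local topology

Fix $y\in E$. Take the copy of $A_j$ enclosing $y$, and rescale it so that $r=L_j$ becomes $r=1$. It is then $(1+o(1))$-bi-Lipschitz to
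$$\{L_j^{-1}\le r\le L_j\}\subset C(X_j,V_\infty^{2/n}g_{X_j}).$$
The enclosed part contains $y$ and has diameter $O(1/j)$.

For a given $K$, choose a subsequence along which the second cap size equals $\varepsilon_K$, and another along which it tends to $0$. The limits are the cones in assertion 2. They do not depend on $y$.

Next take the annulus of Proposition 4(c) enclosing $y$, at scale $R_j\rho_j^{1+1/(2j)}$. By (10), the enclosed part shrinks to a point. The metrics converge locally uniformly to $dx^2+dt^2+V_\infty^2t^2d\theta^2$. So $\mathbb R^{N-2}\times C(S^1)$, with a circle of length $2\pi V_\infty$, is a tangent cone at $y$.

Every neighbourhood of $y$ contains a copy of $K_\sharp$; this accumulation of topology is in the spirit of [Me]. Collapsing the complement of that copy gives a map $Y\to S^2\times S^{N-2}$. Hence its sphere $S^2\times\{\mathrm{pt}\}$ is not null-homologous in $Y$. So $Y$ is not locally contractible at $y$, which proves assertion 3.

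### Hausdorff dimension

Let $\mathfrak m$ be the probability measure on $E$ that gives mass $m_j$ to the part enclosed by each copy of $B_j$. It has no atoms.

Let $U\subset E$ be a Borel set with at least two points. Let $j$ be the largest index such that one copy of $B_j$ encloses $U$. Let $t$ be the diameter of the set of labels $q\in\Lambda_j$ whose holes enclose points of $U$. By Proposition 4(b),
$$4\rho_j\le t\le\min\big(1,\ C_j\operatorname{diam}U/R_j\big).$$
There are at most $C(t/\rho_j)^{N-2}$ such labels. For $j\ge2$, (10) therefore gives
$$\mathfrak m(U)\le Cm_jt^{N-2}\le Cm_jt^{s_j}\le C(\operatorname{diam}U)^{s_j},$$
where $C$ depends only on $N$.

The lower bound on $t$ forces $j\to\infty$ as $\operatorname{diam}U\to0$, and $s_j\to N-2$. The mass distribution principle gives $\dim_HE\ge N-2$. Since $E$ is the singular set of $Y$, the reverse inequality follows from [CC]. ∎

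## 6. Proof of Theorem 2

Start with a spherical cap and attach blocks on the outside. In generation $j$, attach items 4, 3 and 2 of §5, in that order. Take their types from a sequence that decreases strictly from below $v_*$ to some $V_\infty>0$.

Choose $L_j\ge j(D_j+2)$, where $D_j$ is the diameter of the part already constructed, scaled to fit the end $r=1$ of $A_j$. The lengths of the cylinders then diverge, so the manifold is complete. It has $\operatorname{Ric}>0$.

Rescaling at $r=L_j$, as in §5, gives all the required asymptotic cones. At these scales the volume ratios of balls tend to $V_\infty>0$. By Bishop–Gromov, the volume growth is Euclidean. ∎
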